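\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Ab}{\bar{\mathcal{A}}}
\newcommand{\CCh}{\widehat{CC}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ch}{ch}

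\title{Curvature, cyclic homology, and semiregularity in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the semiregularity theorem in mixed characteristic. Let $X$ be smooth and proper over the Witt vectors of a perfect field of odd characteristic, with torsion-free Hodge cohomology. A semiregular perfect complex on the special fiber lifts to $X$ if and only if its crystalline Chern character lies in the Hodge filtration. This establishes the $p$-adic variational Hodge conjecture for such complexes. Ramified bases, families, and dg algebras are treated as well. The proof turns the curvature of an approximate lift into a class in integral cyclic homology.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Semiregularity maps~\cite{Bloch,BF03} send the obstruction to deforming a subvariety or a sheaf to the Hodge cohomology of the ambient variety. In characteristic zero, an object whose semiregularity map is injective deforms as long as its Chern character remains of Hodge type. This theorem is due to Bloch for local complete intersections and to Buchweitz and Flenner for sheaves. It has been extended to perfect complexes and arbitrary infinitesimal deformations~\cite{Pridham,BLM}, and to noncommutative varieties~\cite{Perry}. It is one of the few general methods for producing algebraic cycles, and it underlies Markman's work on Weil classes~\cite{Markman}.

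The parallel problem in mixed characteristic is the $p$-adic variational Hodge conjecture of Fontaine and Messing~\cite[Conjecture 1.2]{BEK}. Let $X$ be smooth and projective over a $p$-adic ring of integers. The conjecture predicts that if the crystalline Chern character of a class on the special fiber lies in the Hodge filtration, then it is the Chern character of a rational $K$-theory class on $X$. For line bundles this is a theorem of Berthelot and Ogus~\cite[Theorem 3.8]{BO}. In general, it is known that a multiple of the class extends to every infinitesimal neighborhood of the special fiber~\cite{BEK,Beilinson,AMMN}; see~\cite{BLMP} for semistable schemes. These results concern $K$-theory classes. They do not supply a compatible system of complexes, so Grothendieck's existence theorem does not apply, and the algebraization of the classes is open.

We prove the conjecture for semiregular complexes by lifting the complexes themselves. Two difficulties separate this from the results just described. The proofs in characteristic zero work over $\Q$-algebras, whereas our thickenings are killed by a power of $p$. And the statements in $K$-theory are rational, whereas each obstruction to lifting a complex is killed by $p$.

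The idea we use comes from Lagrangian Floer theory. Giterman, Solomon, and Tukachinsky~\cite{GST} observe that the curvature of a curved $A_\infty$ algebra is a cocycle in the cyclic complex, and they adjoin the empty word to make it exact. Their open-closed map extends over the empty word when a certain class in the ambient manifold vanishes, and it then annihilates the curvature. In our situation, lifting the differential of a complex without asking that it square to zero produces a curved algebra. The leading term of its curvature is the obstruction class. The open-closed map is replaced by the Morita trace, and the ambient condition is the Hodge condition. To carry this out we need an integral form of the curvature cocycle (Proposition~\ref{prop:universal}). It gives a single class, in a finitely generated $p$-adic module, that controls the obstructions of all orders. Rational information is enough to show that this class vanishes.

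The closest earlier arguments are those of Pridham~\cite{Pridham}, who uses cyclic homology and Goodwillie's theorem, and of Bandiera, Lepri, and Manetti~\cite{BLM}, who use Chern--Simons classes of curved algebras. Both are in characteristic zero. Curvature as an obstruction to deforming objects is a familiar notion; see for example~\cite{LV}. The divided powers in our cocycle reflect the crystalline nature of periodic cyclic homology, studied in~\cite{Getzler,PV}. We know of no earlier general semiregularity theorem in mixed characteristic.

\subsection{Setting}\label{ssec:setting}

Let $R$ be a complete discrete valuation ring with uniformizer $\pi$, fraction field $K$ of characteristic zero, and perfect residue field $k$ of characteristic $p>0$. Let $v$ be the valuation with $v(\pi)=1$, and let $e=v(p)$. Fix an integer
\begin{equation}\label{eq:m}
m>\frac{e}{p-1}.
\end{equation}
When $e<p-1$, for example when $R=W(k)$ and $p$ is odd, we can take $m=1$.

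Write $R_n=R/\pi^n$ and $R_\infty=R$. A subscript $n$ on a scheme, an algebra, or a perfect complex denotes base change to $R_n$, and a bar denotes base change to $k$. Base change of complexes is derived. Differentials raise degree, and homological indices are related to cohomological ones by $H_j=H^{-j}$. Hochschild and cyclic homology are taken relative to $R$ for objects over $R$, and relative to $k$ for objects over $k$.

Throughout, $\A$ is a smooth and proper dg algebra over $R$ with torsion-free terms. Let $\bar E$ be a perfect $\Ab$-module. A closed endomorphism of $\bar E$ is a Hochschild cycle of length one in the dg category $\Perf(\Ab)$. By Morita invariance, we obtain the \textbf{semiregularity map}
\[
\sigma:\Ext^2(\bar E,\bar E)\longrightarrow HH_{-2}(\Perf(\Ab))=HH_{-2}(\Ab).
\]
We call $\bar E$ \textbf{semiregular} if $\sigma$ is injective.

If $X$ is a smooth proper $R$-scheme, then $\Perf(X)\simeq\Perf(\A)$ for some $\A$ as above, so the definition applies to perfect complexes on $\bar X$. For $p>\dim\bar X$ the target of $\sigma$ is $\bigoplus_q H^{q+2}(\bar X,\Omega^q)$, and $\sigma$ is the Hochschild form of the map of Buchweitz and Flenner; compare~\cite{BF08,Pridham}. We use only the definition above, which makes sense for every $p$.

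A perfect complex $\bar E$ on $\bar X$ is \textbf{of Hodge type on $X$} if, for every $i$, the Berthelot--Ogus isomorphism
\[
H^{2i}_{\mathrm{cris}}(\bar X/W(k))\otimes_{W(k)}K\simeq H^{2i}_{\mathrm{dR}}(X_K/K)
\]
takes $\ch_i(\bar E)$ into $\Fil^i$. We say that $X$ has \textbf{torsion-free Hodge cohomology} if all the modules $H^b(X,\Omega^a_{X/R})$ are torsion-free.

\subsection{Statement of results}

\begin{thm}\label{thm:main}
Let $X$ be a smooth proper $R$-scheme with torsion-free Hodge cohomology. Let $E$ be a perfect complex on $X_m$ such that $\bar E$ is semiregular. Then $E$ extends to a perfect complex on $X$ if and only if $\bar E$ is of Hodge type on $X$.
\end{thm}

Thus, for $e<p-1$, every semiregular complex of Hodge type on the special fiber lifts to $X$. In particular, the components of its Chern character are classes of algebraic cycles on $X_K$ with rational coefficients. There is no bound on $\dim X$ in terms of $p$, and $X$ need not be projective.

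The proof rests on an invariant of arbitrary perfect modules, which we call the \textbf{curvature class}.

\begin{thm}\label{thm:kappa}
The curvature of approximate lifts defines a homomorphism
\[
\kappa:K_0(\A_m)\longrightarrow HC_{-2}(\A).
\]
For every integer $n\ge m$, it takes the image of $K_0(\A_n)$ into $\pi^nHC_{-2}(\A)$.
\end{thm}

For a semiregular module, the curvature class determines exactly how far the module extends.

\begin{thm}\label{thm:dg}
Assume that $HH_*(\A)$ is torsion-free. Let $E$ be a perfect $\A_m$-module such that $\bar E$ is semiregular.
\begin{enumerate}
\item\label{it:finite} For an integer $n\ge m$, the module $E$ extends to a perfect $\A_n$-module if and only if $\kappa(E)\in\pi^nHC_{-2}(\A)$.
\item\label{it:infinite} The following are equivalent.
\begin{enumerate}
\item $E$ extends to a perfect $\A$-module.
\item There is an integer $N\ge1$ such that $N[E]$ lies in the image of $K_0(\A_n)$ for all integers $n\ge m$.
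\item $\kappa(E)=0$.
\end{enumerate}
\end{enumerate}
\end{thm}

Next, let $S=R[[t_1,\ldots,t_s]]$ with $s\ge0$, and let $\X$ be a smooth proper $S$-scheme. For $b\in(\pi R)^s$, denote by $X^b$ the $R$-scheme obtained by setting $t=b$. Let $\Def_{\bar E}$ be the \textbf{deformation functor} of a perfect complex $\bar E$ on the closed fiber. It is defined on Artinian local $S$-algebras with residue field $k$.

\begin{thm}\label{thm:family}
Let $E$ be a perfect complex on $X^0_m$ such that $\bar E$ is semiregular. Assume that for every $b\in(\pi^mR)^s$, the scheme $X^b$ has torsion-free Hodge cohomology and $\bar E$ is of Hodge type on $X^b$. Then $\Def_{\bar E}$ is formally smooth over $S$, and $E$ extends to a perfect complex on $\X$.
\end{thm}

The hypothesis involves only a small disk of $R$-points. The conclusion covers the whole family, including its reduction to $k[[t_1,\ldots,t_s]]$ and its arbitrarily ramified points. For $s=0$, it implies that the deformations of $\bar E$ on $\bar X$ are unobstructed.

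As an application, we obtain a criterion for lifting derived equivalences between varieties with trivial canonical bundle. For K3 surfaces, lifting of equivalences was studied by Lieblich and Olsson~\cite{LO}.

\begin{thm}\label{thm:FM}
Assume $e<p-1$. Let $X$ and $Y$ be smooth proper $R$-schemes with geometrically connected fibers and torsion-free Hodge cohomology, such that $\bar X$ and $\bar Y$ have trivial canonical bundles. Let $\bar E$ be the kernel of a Fourier--Mukai equivalence $\Perf(\bar X)\simeq\Perf(\bar Y)$. Then $\bar E$ lifts to the kernel of an equivalence $\Perf(X)\simeq\Perf(Y)$ if and only if it is of Hodge type on $X\times_RY$.
\end{thm}

\subsubsection{Scope of the hypotheses}

The inequality~\eqref{eq:m} is sharp. Theorem~\ref{thm:main} fails for $m=e/(p-1)$, already for line bundles on abelian surfaces; see Section~\ref{sssec:sharp}. Hodge cohomology is torsion-free for abelian schemes, K3 surfaces, smooth complete intersections in projective space, and products of these.

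We impose the Hodge condition on the entire Chern character. We do not prove the finer statement, known in characteristic zero~\cite{Bloch,BF03}, in which only some components of $\sigma$ and of the Chern character are used. The conjecture of Fontaine and Messing for arbitrary classes remains open.

\subsection{Outline of the paper}

Section~\ref{sec:cyclic} constructs the integral curvature cocycle of a curved dg category. Section~\ref{sec:background} collects the results we need on dg algebras, schemes, and $K$-theory. In Section~\ref{sec:kappa} we define the curvature class, establish its properties, and prove Theorem~\ref{thm:kappa}. Theorems~\ref{thm:dg}, \ref{thm:main}, and~\ref{thm:FM} are proved in Section~\ref{sec:lifting}. Section~\ref{sec:families} treats families.

\section{Cyclic homology of a curved dg category}\label{sec:cyclic}

In~\cite{GST}, cyclic homology is computed by Connes' complex of coinvariants. That complex is not homotopy invariant over $R$ or $k$, so we work with the cyclic bicomplex. The price is that the curvature is no longer a cocycle by itself and needs infinitely many correction terms.

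\subsection{Notation}

For a complex $M$ of torsion-free $R$-modules, let $\widehat M$ be its termwise $\pi$-adic completion. The terms of $\widehat M$ are torsion-free, and $\widehat M/\pi=M/\pi$.

\begin{lm}\label{lm:nakayama}
Let $f:M\to M'$ be a chain map of complexes of torsion-free $R$-modules.
\begin{enumerate}
\item\label{it:nak1} If $f$ is a quasi-isomorphism modulo $\pi$, then $\widehat f$ is a quasi-isomorphism.
\item\label{it:nak2} If every $H^i(M)$ is finitely generated, then $M\to\widehat M$ is a quasi-isomorphism.
\end{enumerate}
\end{lm}

\begin{proof}
The cone $Z$ of $\widehat f$ is complete and torsion-free, and $Z/\pi$ is acyclic. So a cocycle $x_0\in Z$ can be written as $x_0=du_0+\pi x_1$, and $x_1$ is a cocycle because $Z$ is torsion-free. Iterating gives $x_0=d(\sum_i\pi^iu_i)$. This proves~\eqref{it:nak1}.

For~\eqref{it:nak2}, choose a quasi-isomorphism $F\to M$, where $F$ is a direct sum of finite free two-term resolutions of the modules $H^i(M)$. Then $F=\widehat F$, and $\widehat F\to\widehat M$ is a quasi-isomorphism by~\eqref{it:nak1}.
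\end{proof}

A \textbf{curved dg category} $\B$ over $R$ is a small graded $R$-linear category with torsion-free morphism modules, together with a derivation $d$ of degree one and elements $h_P\in\End^2(P)$, such that
\[
dh_P=0,\qquad d^2f=h_Qf-fh_P\quad\text{for }f\in\Hom(P,Q).
\]
The same definition makes sense over $\Z$. A \textbf{strict functor} is a graded linear functor that preserves $d$ and the curvatures $h_P$. With the usual signs, $\B$ is a curved $A_\infty$ category in which $\mu_0,\mu_1,\mu_2$ are the curvature, the derivation, and the composition.

We say that $\B$ has \textbf{small curvature} if $h_P\in\pi^m\End(P)$ for all $P$. In that case $\bar\B=\B/\pi$ is a dg category over $k$.

\subsection{The cyclic bicomplex}

Let $C(\B)$ be the direct sum, over $l\ge1$, of the modules of cyclically composable words $x_1\otimes\cdots\otimes x_l$ in the shifted morphism modules of $\B$. We normalize the grading so that a word of length one has the degree of its letter in $\B$. Let $\tau$ be the rotation of words, with its Koszul sign, and set $\mathsf N=1+\tau+\cdots+\tau^{l-1}$ on words of length $l$.

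The bar differential $b'$ applies one of the operations $\mu_q$ to $q$ consecutive letters in all possible ways. The Hochschild differential $b$ does the same with cyclically consecutive letters. In particular, $b'$ inserts the curvature in $l+1$ places and $b$ inserts it in $l$ places. The following identities are standard; compare~\cite{GJ}.

\begin{lm}\label{lm:identities}
We have $b^2=0$, $(b')^2=0$, $b(1-\tau)=(1-\tau)b'$, and $b'\mathsf N=\mathsf Nb$.
\end{lm}

\begin{proof}
Since $C(\B)$ is torsion-free, we can check the identities over a field of characteristic zero. The first three are in~\cite[Section 2]{GST}, and the presence of several objects does not affect the calculation.

For the fourth, let $\iota_q$ apply $\mu_q$ to the first $q$ letters of a word. On words of length $l$, the part of $b'$ involving $\mu_q$ is $\sum_{i=0}^{l-q}\tau^i\iota_q\tau^{-i}$, and its values have length $l-q+1$. So its composition with $\mathsf N$ is $\mathsf N\iota_q\mathsf N$. The corresponding part of $b$ agrees with $\iota_q\mathsf N$ modulo the image of $1-\tau$. So its contribution to $\mathsf Nb$ is also $\mathsf N\iota_q\mathsf N$.
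\end{proof}

Let $CC(\B)$ be the direct sum total complex of
\[
(C(\B),b)\xleftarrow{\;1-\tau\;}(C(\B),-b')\xleftarrow{\;\mathsf N\;}(C(\B),b)\xleftarrow{\;1-\tau\;}\cdots,
\]
where the columns are numbered $0,1,2,\ldots$ from the left. Denote its differential by $D$ and its completion by $\CCh(\B)$. Strict functors induce chain maps.

For a dg category, $C$ and $CC$ compute Hochschild and cyclic homology, and the inclusion of column zero induces the map $I:HH_j\to HC_j$. If $\B$ has small curvature, then
\begin{equation}\label{eq:reduction}
\CCh(\B)/\pi=CC(\bar\B).
\end{equation}

\subsection{The curvature cocycle}

The universal example is the algebra $\Z[h]$, with $h$ of degree two, zero derivation, and curvature $h$. Grade $CC(\Z[h])$ by the total power of $h$, which we call the \textbf{weight}. Write $D=D_0+D_1$, where $D_1$ consists of the terms that insert the curvature. Then $D_0$ preserves weight and $D_1$ raises it by one. Hence
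\[
D_0^2=0,\qquad D_0D_1+D_1D_0=0,\qquad D_1^2=0.
\]

\begin{prop}\label{prop:universal}
There are elements $y_j\in CC(\Z[h])$, for $j\ge1$, of degree two and weight $j$, such that $y_1$ is the one-letter word $h$ in column zero, $D_0y_1=0$, and
\begin{equation}\label{eq:y}
D_0y_j=-j\,D_1y_{j-1},\qquad j\ge2.
\end{equation}
\end{prop}

\begin{proof}
Clearly $D_0y_1=0$. Suppose $j\ge2$ and $y_1,\ldots,y_{j-1}$ have been chosen. Then
\[
D_0D_1y_{j-1}=-D_1D_0y_{j-1}.
\]
The right-hand side vanishes, directly if $j=2$, and by~\eqref{eq:y} and $D_1^2=0$ if $j>2$. So $D_1y_{j-1}$ is a $D_0$-cocycle of degree three and weight $j$.

Since $h$ has even degree, $(CC(\Z[h]),D_0)$ is the usual cyclic complex of the ungraded polynomial ring, with a different grading. Homological degree $i$ in weight $j$ corresponds to our degree $2j-i$. By~\cite[Theorem 3.1.6]{Loday}, the weight $j$ part of the cyclic homology of the polynomial ring in degree $i$ is the group homology $H_i(\Z/j,\Z)$. For $i=2j-3>0$, this group is killed by $j$. Thus $-jD_1y_{j-1}$ has a primitive $y_j$.
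\end{proof}

Fix the elements $y_j$ once and for all. Let $\B$ have small curvature, and let $P$ be an object of $\B$. For $g\in\End^2(P)$, denote by $y_j(g)\in CC(\B)$ the result of substituting $g$ for $h$. Define the \textbf{curvature cocycle} of $P$ by
\begin{equation}\label{eq:z}
z(P):=\sum_{j\ge1}\frac{1}{j!}\,y_j(h_P).
\end{equation}

\begin{prop}\label{prop:z}
The series~\eqref{eq:z} converges to a cocycle of degree two in $\CCh(\B)$, and strict functors preserve it. If $h_P=\pi^ng$ with $n\ge m$, then $z(P)=\pi^nw$, where $w$ is a cocycle that is congruent modulo $\pi$ to the one-letter word $g$ in column zero.
\end{prop}

\begin{proof}
We have $y_j(h_P)=\pi^{nj}y_j(g)$. Since $v(j!)\le e(j-1)/(p-1)$,
\[
v\left(\frac{\pi^{n(j-1)}}{j!}\right)\ge(j-1)\left(n-\frac{e}{p-1}\right).
\]
By~\eqref{eq:m}, the right-hand side is positive for $j\ge2$ and tends to infinity with $j$. Therefore
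\[
w:=\sum_{j\ge1}\frac{\pi^{n(j-1)}}{j!}\,y_j(g)
\]
converges in $\CCh(\B)$, is congruent to $g$ modulo $\pi$, and satisfies $z(P)=\pi^nw$.

The substitution $h\mapsto h_P$ is a strict morphism, so it commutes with $D$. By~\eqref{eq:y}, applying $D$ to the sum of the first $j$ terms of~\eqref{eq:z} gives $(D_1y_j)(h_P)/j!$. This lies in $(\pi^{n(j+1)}/j!)\,CC(\B)$ and so tends to zero. Hence $Dz(P)=0$, and $Dw=0$ because $\CCh(\B)$ is torsion-free. Compatibility with strict functors is clear from~\eqref{eq:z}.
\end{proof}

\begin{rem}\label{rem:extended}
The cocycle $z(P)$ is an integral replacement for the cocycle $\mu_0$ of~\cite{GST}. The division by two used there is the case $j=2$ of~\eqref{eq:y}. Following~\cite{GST}, one can form the \textbf{extended cyclic complex}
\[
\CCh{}^+(\End(P)):=\CCh(\End(P))\oplus R\cdot\varnothing,\qquad D\varnothing:=z(P),
\]
by adjoining the empty word $\varnothing$ in degree one. A chain map defined on $\CCh(\End(P))$ extends over the empty word precisely when it takes $z(P)$ to a coboundary.
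\end{rem}

\section{Algebraic and geometric background}\label{sec:background}

\subsection{Smooth and proper dg algebras}

We use Morita invariance in the following form~\cite{Keller99}.

\begin{prop}\label{prop:morita}
Let $\mathcal C$ be a full dg subcategory of a dg category $\mathcal D$ over $k$. Assume that every object of $\mathcal D$ is obtained, up to homotopy equivalence, from objects of $\mathcal C$ by shifts, cones, and direct summands. Then $C(\mathcal C)\to C(\mathcal D)$ and $CC(\mathcal C)\to CC(\mathcal D)$ are quasi-isomorphisms.
\end{prop}

\begin{lm}\label{lm:HC}
The modules $HC_j(\A)$ are finitely generated. If $HH_*(\A)$ is torsion-free, then they are free, and $I:HH_j(\Ab)\to HC_j(\Ab)$ is injective for all $j$.
\end{lm}

\begin{proof}
Since $\A$ is smooth and proper, its Hochschild complex is perfect over $R$. The filtration by columns shows that $HC_j(\A)$ is finitely generated, and that it vanishes for $j\ll0$. Consider Connes' exact sequence
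\[
\cdots\longrightarrow HC_{j-1}(\A)\xrightarrow{\;B\;}HH_j(\A)\xrightarrow{\;I\;}HC_j(\A)\longrightarrow HC_{j-2}(\A)\longrightarrow\cdots.
\]
Kaledin's degeneration theorem~\cite{Kaledin} says that $B$ vanishes for a smooth proper dg algebra over a field of characteristic zero. So $B\otimes K=0$. If $HH_*(\A)$ is torsion-free, it follows that $B=0$. By induction on $j$, each $HC_j(\A)$ is free and $I$ is split injective. Since all the homology modules are free, their formation commutes with reduction modulo $\pi$. The last claim follows.
\end{proof}

For a smooth and proper dg algebra over a commutative ring, a dg module is perfect if and only if its underlying complex is perfect over that ring~\cite[Lemma 2.8]{TV}. This gives the following criterion.

\begin{lm}\label{lm:perfect}
Let $1\le n\le\infty$. Let $M$ be a dg $\A_n$-module whose terms are flat over $R_n$, and complete if $n=\infty$. Assume that $H^*(M/\pi)$ is finite dimensional. Then $M$ is perfect, and $M/\pi^j$ is its derived base change to $R_j$ for every integer $j\le n$.
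\end{lm}

\begin{proof}
Choose a homogeneous basis of $M/\pi$ consisting of elements $\bar c_\alpha$, their differentials $d\bar c_\alpha$, and finitely many cocycles $\bar x_i$. Lift $\bar c_\alpha$ and $\bar x_i$ to $M$. By flatness, the elements $c_\alpha,dc_\alpha,x_i$ form a basis of $M$ over $R_n$. For $n=\infty$, they form a topological basis in each degree.

The closed span of the $c_\alpha$ and $dc_\alpha$ is a contractible subcomplex and a graded direct summand. The quotient is free of finite rank. So $M$ is homotopy equivalent over $R_n$ to a bounded complex of finite free modules. Both claims follow.
\end{proof}

\subsection{Schemes}\label{ssec:schemes}

Let $X$ be a smooth proper $R$-scheme. It has a compact generator~\cite{BV}. Let $\A$ be a model with torsion-free terms for the derived endomorphism algebra of that generator. Then $\A$ is smooth and proper~\cite[Lemma 3.27]{TV}. The restriction of the generator to $X_n$ is again a generator, so there are equivalences
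\[
\Perf(X_n)\simeq\Perf(\A_n),\qquad 1\le n\le\infty,
\]
compatible with base change. Moreover, $HH_*(\A)=HH_*(X/R)$ by~\cite{Keller98}.

\begin{lm}\label{lm:HKR}
If $X$ has torsion-free Hodge cohomology, then $HH_*(\A)$ is torsion-free.
\end{lm}

\begin{proof}
The Hochschild--Kostant--Rosenberg spectral sequence starts from the modules $H^b(X,\Omega^a_{X/R})$ and converges to $HH_{a-b}(X/R)$. It degenerates after tensoring with $K$~\cite{Yekutieli}. A map between torsion-free modules that vanishes over $K$ is zero, so by induction on the page it degenerates over $R$. Thus $HH_*(X/R)$ has a finite filtration with torsion-free quotients.
\end{proof}

\subsection{Lifting classes in $K$-theory}

The next result is the only place where crystalline cohomology enters. It is due to Antieau, Mathew, Morrow, and Nikolaus~\cite[Theorem D and Section 4]{AMMN}. For $X$ projective over $W(k)$ and $p>\dim\bar X+6$, the statement we need was proved earlier by Bloch, Esnault, and Kerz~\cite[Theorem 1.3]{BEK}.

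\begin{prop}\label{prop:AMMN}
Let $X$ be a smooth proper $R$-scheme, and let $K_0^{\mathrm{cts}}(X)$ be $\pi_0$ of the homotopy limit of the $K$-theory spectra of the schemes $X_n$. A class in $K_0(\bar X)\otimes\Q$ lifts to $K_0^{\mathrm{cts}}(X)\otimes\Q$ if and only if its crystalline Chern character lies in $\bigoplus_i\Fil^iH^{2i}_{\mathrm{dR}}(X_K/K)$.
\end{prop}

In particular, if $\bar E$ is of Hodge type on $X$, there is one integer $N\ge1$ such that $N[\bar E]$ lifts to $K_0(X_n)$ for all integers $n\ge1$.

\begin{prop}\label{prop:nil}
The kernel of $K_0(X_m)\to K_0(\bar X)$ is a torsion group.
\end{prop}

\begin{proof}
On rings in which $p$ is nilpotent, $K$-theory with $p$ inverted is invariant under nilpotent extensions~\cite{Weibel}. The same holds for $X_m$ by Zariski descent~\cite{TT}.
\end{proof}

\section{The curvature class of a perfect module}\label{sec:kappa}

\subsection{Structure}

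Recall that a dg module is \textbf{semi-free} if it has a well-ordered homogeneous basis in which the differential of each basis element lies in the submodule generated by the earlier ones. Every dg module has a semi-free resolution. Morphisms out of a semi-free module in the derived category are homotopy classes of chain maps. We allow infinite bases, because a perfect module may be only a direct summand of a module with a finite one.

\begin{dfn}
A \textbf{curved module} is a free graded right $\A$-module $P$, together with an $R$-linear operator $\partial$ of degree one that satisfies the Leibniz rule, such that $\partial^2\equiv0\pmod{\pi^m}$ and $P/\pi^m$ is a semi-free perfect dg module over $\A_m$. We call $P$ a \textbf{curved lift} of any module isomorphic to $P/\pi^m$ in $\Perf(\A_m)$.
\end{dfn}

The operator $h_P:=\partial^2$ is $\A$-linear. For curved modules $P$ and $Q$, let $\Hom(P,Q)$ be the graded module of $\A$-linear maps, with $df=\partial f-(-1)^{|f|}f\partial$. In each degree it is a product of terms of $Q$. Hence it is torsion-free, and
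\begin{equation}\label{eq:hom}
\Hom(P,Q)/\pi^n=\Hom(P/\pi^n,Q/\pi^n).
\end{equation}
Thus curved modules form a curved dg category $\T$ with small curvature. To make $\T$ a small category, we bound the size of the bases by a sufficiently large infinite cardinal.

\begin{lm}\label{lm:exist}
Let $n\ge m$ be an integer and let $F$ be a perfect $\A_n$-module. Then $F_m$ has a curved lift $P$ with $h_P\in\pi^n\End(P)$.
\end{lm}

\begin{proof}
Replace $F$ by a semi-free resolution. Let $P$ be the free graded $\A$-module on the same basis. Lift the differentials of the basis elements to $P$, and extend by the Leibniz rule. Then $P/\pi^n=F$, so $\partial^2\equiv0\pmod{\pi^n}$. The module $P/\pi^m$ is semi-free and represents $F_m$.
\end{proof}

The free module $\A$ is an object of $\T$ with zero curvature and endomorphism algebra $\A$.

\begin{prop}\label{prop:trace}
The inclusion $\A\subset\T$ induces an isomorphism
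\[
HC_{-2}(\A)\xrightarrow{\;\sim\;}H^2(\CCh(\T)).
\]
It is compatible with reduction modulo $\pi$ and the Morita isomorphism $HC_{-2}(\Ab)\simeq HC_{-2}(\bar\T)$.
\end{prop}

\begin{proof}
By~\eqref{eq:hom}, $\bar\T$ is a dg category of semi-free perfect $\Ab$-modules that contains $\Ab$. So $CC(\Ab)\to CC(\bar\T)$ is a quasi-isomorphism by Proposition~\ref{prop:morita}. By~\eqref{eq:reduction} and Lemma~\ref{lm:nakayama}\eqref{it:nak1}, so is $\CCh(\A)\to\CCh(\T)$. Finally, $\CCh(\A)$ computes $HC_*(\A)$ by Lemmas~\ref{lm:HC} and~\ref{lm:nakayama}\eqref{it:nak2}.
\end{proof}

We identify the two groups by means of Proposition~\ref{prop:trace}, and define
\[
\kappa(P):=[z(P)]\in HC_{-2}(\A).
\]
In the language of Remark~\ref{rem:extended}, the map $\CCh(\End(P))\to\CCh(\T)$ plays the role of the open-closed map. It extends over the empty word if and only if $\kappa(P)=0$.

\subsection{Properties}

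\subsubsection{Acyclic modules}

\begin{prop}\label{prop:acyclic}
If $P/\pi$ is acyclic, then $\kappa(P)=0$.
\end{prop}

\begin{proof}
An acyclic semi-free module is contractible, so the dg algebra $\End(P)/\pi$ is acyclic. Its tensor powers over $k$ are then acyclic, and so is $CC(\End(P)/\pi)$. By Lemma~\ref{lm:nakayama}\eqref{it:nak1}, the complex $\CCh(\End(P))$ is acyclic. It contains the cocycle $z(P)$.
\end{proof}

\subsubsection{Additivity}

\begin{prop}\label{prop:additive}
Let $P'\subset P$ be a submodule preserved by $\partial$, and assume that $P'$, $P$, and $P''=P/P'$ are curved modules. Then $\kappa(P)=\kappa(P')+\kappa(P'')$.
\end{prop}

\begin{proof}
We follow the usual proof of additivity for invariants of categories. Let $\U$ be the curved dg category whose objects are all pairs $(P'\subset P)$ as in the statement, and whose morphisms are the $\A$-linear maps that preserve the submodules. The curvature of a pair is $h_P$. Every pair splits as a graded module, since $P''$ is free. It follows that $\U$ has small curvature, and that the morphisms of $\bar\U$ are the maps between the reductions that preserve the submodules.

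There are strict functors $f',f,f'':\U\to\T$, which take a pair to $P',P,P''$ respectively. There are also fully faithful strict functors $i_0,i_1:\T\to\U$, given by
\[
i_0(P)=(P\subset P),\qquad i_1(P)=(0\subset P).
\]
Let $\U_0\subset\U$ be the full subcategory formed by the images of $i_0$ and $i_1$. We have $\Hom(i_0P,i_1Q)=0$ for all $P,Q$. So a nonzero cyclically composable word in $\U_0$ lies entirely in one of the two images, and
\[
CC(\U_0)=CC(\T)\oplus CC(\T).
\]

In $\bar\U$, a graded splitting exhibits the pair $(P'\subset P)$ as the cone of a closed morphism $i_1P''[-1]\to i_0P'$. By Proposition~\ref{prop:morita} and Lemma~\ref{lm:nakayama}\eqref{it:nak1}, the map
\[
(i_0)_*+(i_1)_*:\CCh(\T)\oplus\CCh(\T)\longrightarrow\CCh(\U)
\]
is therefore a quasi-isomorphism. On the other hand,
\[
f\circ i_0=f'\circ i_0=\mathrm{id},\quad f''\circ i_0=0,\qquad f\circ i_1=f''\circ i_1=\mathrm{id},\quad f'\circ i_1=0.
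\]
Hence $f_*=f'_*+f''_*$ on $H^2(\CCh(\U))$. Apply this identity to the curvature cocycle of the pair $(P'\subset P)$, and use the fact that strict functors preserve curvature cocycles.
\end{proof}

\subsubsection{Leading term}

\begin{prop}\label{prop:leading}
Let $P$ be a curved module with $h_P=\pi^ng$, where $n\ge m$. Write $\bar P=P/\pi$.
\begin{enumerate}
\item\label{it:lead1} The reduction $\bar g$ is closed, and so defines a class $o\in\Ext^2(\bar P,\bar P)$.
\item\label{it:lead2} We have $\kappa(P)=\pi^nc$ for a class $c\in HC_{-2}(\A)$ whose image in $HC_{-2}(\Ab)$ is $I(\sigma(o))$.
\item\label{it:lead3} If $o=0$, there is $u\in\End^1(P)$ such that $(\partial-\pi^nu)^2\equiv0\pmod{\pi^{n+1}}$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $dh_P=0$ and $\End(P)$ is torsion-free, $dg=0$. Since $\bar P$ is semi-free, $\End(P)/\pi$ computes $\Ext^*(\bar P,\bar P)$. This gives~\eqref{it:lead1}.

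For~\eqref{it:lead2}, let $c$ be the class of the cocycle $w$ of Proposition~\ref{prop:z}. Its reduction is the one-letter word $\bar g$ in column zero of $CC(\bar\T)$. By the definitions of $\sigma$ and $I$, this word represents $I(\sigma(o))$.

For~\eqref{it:lead3}, choose $u$ with $du\equiv g\pmod\pi$. Then
\[
(\partial-\pi^nu)^2=\pi^n(g-du)+\pi^{2n}u^2\equiv0\pmod{\pi^{n+1}}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:kappa}}

Let $P$ and $Q$ be curved modules, and let $\varphi:P/\pi^m\to Q/\pi^m$ be a chain map of $\A_m$-modules. By~\eqref{eq:hom}, it lifts to an $\A$-linear map $\tilde\varphi:P\to Q$ of degree zero, which need not be closed. Equip $Z=Q\oplus P[1]$ with the usual operator of a mapping cone, built from $\tilde\varphi$. Then $Z/\pi^m$ is the cone of $\varphi$, which is semi-free and perfect. So $Z$ is a curved module. It contains $Q$ with quotient $P[1]$, and Proposition~\ref{prop:additive} gives
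\[
\kappa(Z)=\kappa(Q)+\kappa(P[1]).
\]
Take $Q=P$ and $\varphi=\mathrm{id}$. Then $Z/\pi$ is acyclic, so $\kappa(P[1])=-\kappa(P)$ by Proposition~\ref{prop:acyclic}. Thus, in general,
\begin{equation}\label{eq:cone}
\kappa(Z)=\kappa(Q)-\kappa(P).
\end{equation}

If $\varphi$ is a quasi-isomorphism, its cone is contractible. Then $Z/\pi$ is acyclic, and $\kappa(P)=\kappa(Q)$. Every isomorphism in $\Perf(\A_m)$ between semi-free modules is represented by a chain map. Hence all curved lifts of a perfect $\A_m$-module $E$ have the same curvature class. Curved lifts exist by Lemma~\ref{lm:exist}, and we denote this class by $\kappa(E)$.

Every distinguished triangle in $\Perf(\A_m)$ is isomorphic to the cone triangle of a chain map between semi-free modules. So~\eqref{eq:cone} shows that $\kappa$ defines a homomorphism on $K_0(\A_m)$.

Finally, let $F$ be a perfect $\A_n$-module. By Lemma~\ref{lm:exist} and Proposition~\ref{prop:leading}\eqref{it:lead2}, the class $\kappa(F_m)$ is divisible by $\pi^n$. The classes $[F]$ generate $K_0(\A_n)$, so the proof is complete.
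\qed

\section{Lifting semiregular objects}\label{sec:lifting}

\subsection{Modules over a dg algebra}

\begin{prop}\label{prop:step}
Under the assumptions of Theorem~\ref{thm:dg}, let $(P,\partial)$ be a curved lift of $E$ with $\partial^2\equiv0\pmod{\pi^j}$, where $j\ge m$. Assume that $\kappa(E)\in\pi^{j+1}HC_{-2}(\A)$. Then $E$ has a curved lift $(P,\partial')$ with
\[
\partial'\equiv\partial\pmod{\pi^j},\qquad(\partial')^2\equiv0\pmod{\pi^{j+1}}.
\]
\end{prop}

\begin{proof}
Let $o$ and $c$ be as in Proposition~\ref{prop:leading}, so that $\kappa(E)=\pi^jc$. By Lemma~\ref{lm:HC}, the module $HC_{-2}(\A)$ is torsion-free. Hence $c$ is divisible by $\pi$, and $I(\sigma(o))=0$. The map $I$ is injective by Lemma~\ref{lm:HC}, and $\sigma$ is injective by assumption. So $o=0$.

Set $\partial'=\partial-\pi^ju$, with $u$ as in Proposition~\ref{prop:leading}\eqref{it:lead3}. Since $j\ge m$, the dg module $P/\pi^m$ is unchanged. Thus $(P,\partial')$ is again a curved lift of $E$.
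\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dg}]
If $E$ extends to $\A_n$, then $\kappa(E)$ is divisible by $\pi^n$ by Theorem~\ref{thm:kappa}. Conversely, assume that $\kappa(E)$ is divisible by $\pi^n$. Start from any curved lift of $E$ and apply Proposition~\ref{prop:step} for $j=m,\ldots,n-1$. This gives a curved lift $P$ with $\partial^2\equiv0\pmod{\pi^n}$. Since $\Ab$ is proper and $\bar E$ is perfect, $H^*(P/\pi)$ is finite dimensional. By Lemma~\ref{lm:perfect}, $P/\pi^n$ is a perfect $\A_n$-module that extends $E$. This proves~\eqref{it:finite}.

In~\eqref{it:infinite}, it is clear that (a) implies (b). Assume (b). By Theorem~\ref{thm:kappa}, the class $N\kappa(E)$ is divisible by every power of $\pi$. It lies in a finitely generated free $R$-module, so $\kappa(E)=0$.

Assume (c). Then Proposition~\ref{prop:step} applies for every $j\ge m$. It yields operators $\partial_j$ on a single graded module $P$, with
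\[
\partial_{j+1}\equiv\partial_j\pmod{\pi^j},\qquad\partial_j^2\equiv0\pmod{\pi^j}.
\]
They converge to an operator on $\widehat P$ that satisfies the Leibniz rule and squares to zero. By Lemma~\ref{lm:perfect}, the resulting dg $\A$-module is perfect. Its base change to $R_m$ is $P/\pi^m\simeq E$. This proves (a).
\end{proof}

\subsection{Complexes on a scheme}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $E$ extends to $X$, then $[\bar E]$ lifts to $K_0^{\mathrm{cts}}(X)$. So $\bar E$ is of Hodge type by Proposition~\ref{prop:AMMN}.

Conversely, assume that $\bar E$ is of Hodge type. Choose $\A$ as in Section~\ref{ssec:schemes}. By Lemmas~\ref{lm:HKR} and~\ref{lm:HC}, the module $HH_*(\A)$ is torsion-free, and $HC_{-2}(\A)$ is free of finite rank.

By Proposition~\ref{prop:AMMN}, there are an integer $N\ge1$ and classes $\xi_n\in K_0(X_n)$, for all $n\ge m$, that restrict to $N[\bar E]$. By Proposition~\ref{prop:nil}, the difference $\xi_n|_{X_m}-N[E]$ is torsion, so $\kappa$ vanishes on it. By Theorem~\ref{thm:kappa},
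\[
N\kappa(E)=\kappa(\xi_n|_{X_m})\in\pi^nHC_{-2}(\A)\qquad\text{for all }n\ge m.
\]
Hence $\kappa(E)=0$. By Theorem~\ref{thm:dg}, $E$ extends to an object of $\Perf(\A)\simeq\Perf(X)$.
\end{proof}

\begin{rem}
We expect that $\kappa(E)$ is the reduction modulo the Hodge filtration of a crystalline Chern character in periodic cyclic homology, as provided by~\cite{PV,AMMN}. We neither prove nor use such an identification.
\end{rem}

\subsection{Examples}

For a smooth proper $k$-scheme $M$, the Hochschild complex has an augmentation to $R\Gamma(M,\O_M)$. The definition of $\sigma$ makes sense in every degree $i$, and the composition
\begin{equation}\label{eq:aug}
\Ext^i(\bar E,\bar E)\xrightarrow{\;\sigma\;}HH_{-i}(M)\longrightarrow H^i(M,\O_M)
\end{equation}
is the usual trace. In particular, line bundles are semiregular.

\subsubsection{Sharpness}\label{sssec:sharp}

Assume that $k$ is algebraically closed and that $R$ contains a primitive $p$-th root of unity $\zeta$. Set $m_0=v(\zeta-1)=e/(p-1)$. Let $G$ and $G'$ be the lifts of an ordinary elliptic curve with Serre--Tate parameters $1$ and $\zeta$. By Serre--Tate theory~\cite{Katz}, the identity of the special fiber lifts to an isomorphism $G_{m_0}\simeq G'_{m_0}$, but not to a homomorphism $G\to G'$. Multiplication by $p$ does lift to a homomorphism $G\to G'$.

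Let $X=G\times_RG'$, and let $E$ be the line bundle on $X_{m_0}$ defined by the graph of the isomorphism. Over each base, a line bundle on the product is determined by its restrictions to the two factors and a homomorphism between them. Line bundles on the factors always lift. So $\bar E^{\otimes p}$ lifts to $X$ and $\bar E$ does not. Thus $\bar E$ is semiregular and of Hodge type, but $E$ does not extend. A perfect complex on $X$ that extends a line bundle is itself a line bundle, so Theorem~\ref{thm:main} fails with $m_0$ in place of $m$.

\subsubsection{Canonical lifts}

\begin{cor}
Let $p$ be odd, and let $X$ be the canonical lift to $W(k)$ of an ordinary abelian variety. Then every semiregular perfect complex on $\bar X$ lifts to $X$.
\end{cor}

\begin{proof}
For the canonical lift, $\Fil^1H^1_{\mathrm{dR}}(X_K/K)$ is the part of slope one; see~\cite[Appendix]{Messing} and~\cite{Katz}. Taking exterior powers, $\Fil^iH^{2i}_{\mathrm{dR}}(X_K/K)$ is the part of slope at least $i$. Frobenius multiplies $\ch_i(\bar E)$ by $p^i$, so every perfect complex is of Hodge type. Apply Theorem~\ref{thm:main} with $m=1$.
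\end{proof}

\subsubsection{Derived equivalences}

The following criterion is familiar in characteristic zero.

\begin{lm}\label{lm:CY}
Let $M$ be a smooth, proper, geometrically connected $k$-scheme of dimension $d$ with trivial canonical bundle, and let $\bar E$ be a perfect complex on $M$. If the evaluation map $HH^{d-2}(M)\to\Ext^{d-2}(\bar E,\bar E)$ is surjective, then $\bar E$ is semiregular.
\end{lm}

\begin{proof}
Let $x\in\Ext^2(\bar E,\bar E)$ be nonzero. By Serre duality, there is $x'\in\Ext^{d-2}(\bar E,\bar E)$ such that $x'x$ has nonzero trace. By~\eqref{eq:aug}, $\sigma(x'x)\ne0$. Let $\xi\in HH^{d-2}(M)$ evaluate to $x'$. The cap product of a Hochschild cochain with a one-letter word is composition with the value of the cochain on the object. Hence $\xi\cap\sigma(x)=\pm\sigma(x'x)$, and $\sigma(x)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FM}]
Convolution with $\bar E$ is an equivalence $\Perf(\bar X\times\bar X)\simeq\Perf(\bar X\times\bar Y)$ that takes $\O_\Delta$ to $\bar E$. So it induces an isomorphism
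\[
HH^*(\bar X)=\Ext^*(\O_\Delta,\O_\Delta)\xrightarrow{\;\sim\;}\Ext^*(\bar E,\bar E).
\]
This isomorphism takes $\xi$ to the evaluation on $\bar E$ of the class $\xi\otimes1\in HH^*(\bar X\times\bar Y)$, up to the standard identification of the Hochschild cohomology of a category with that of its opposite. By Lemma~\ref{lm:CY}, $\bar E$ is semiregular.

By the K\"unneth formula, $X\times_RY$ has torsion-free Hodge cohomology. So Theorem~\ref{thm:main}, with $m=1$, shows that $\bar E$ lifts if and only if it is of Hodge type.

It remains to see that any lift $E$ defines an equivalence. The unit and counit for the functor of $E$ and its adjoint are given by morphisms of perfect kernels. Their cones vanish on the special fiber. The supports of these cones are closed in schemes proper over $R$, so they are empty.
\end{proof}

\section{Families}\label{sec:families}

In this section we pass from deformations over the rings $R_n$ to deformations over arbitrary Artinian rings. Let $S$ and $\X$ be as in Theorem~\ref{thm:family}, and let $\m$ be the maximal ideal of $S$.

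\subsection{Structure}

For an Artinian local $S$-algebra $\Lambda$ with residue field $k$, the set $\Def_{\bar E}(\Lambda)$ consists of the isomorphism classes of perfect complexes on $\X\otimes_S\Lambda$ together with an identification of their restriction to the closed fiber with $\bar E$.

Perfect complexes can be glued along pushouts of closed immersions~\cite[Section 16.2]{Lurie}, and the tangent space $\Ext^1(\bar E,\bar E)$ has finite dimension $r$. So $\Def_{\bar E}$ satisfies Schlessinger's conditions (H1)--(H3), and it has a hull~\cite{Schlessinger}. That is, there are a ring
\begin{equation}\label{eq:hull}
T=S[[x_1,\ldots,x_r]]/J,\qquad J\subset\m\,S[[x]]+(x_1,\ldots,x_r)^2,
\end{equation}
and a formally smooth morphism of functors $\Hom_S(T,-)\to\Def_{\bar E}$. If $J=0$, then $\Def_{\bar E}$ is formally smooth over $S$.

\subsection{Proof of Theorem~\ref{thm:family}}

The complex $E$ is a deformation of $\bar E$ over $R_m=S/(\pi^m,t_1,\ldots,t_s)$. So it is induced by a homomorphism $T\to R_m$. Choose $a_0\in(\pi R)^r$ that reduces to the image of $x$ under this homomorphism. We claim that
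\begin{equation}\label{eq:vanish}
f(b,a)=0\qquad\text{for all }f\in J,\quad b\in(\pi^mR)^s,\quad a\in a_0+(\pi^mR)^r.
\end{equation}

Fix $b$ and $a$. We show by induction on $n\ge m$ that $f(b,a)\equiv0\pmod{\pi^n}$ for all $f\in J$. The case $n=m$ holds by the choice of $a_0$.

Assume the statement for $n$. Then $(b,a)$ defines a homomorphism $T\to R_n$, and hence a deformation of $\bar E$ to $X^b_n$. The integer $n$ also satisfies~\eqref{eq:m}. So Theorem~\ref{thm:main}, with $n$ in place of $m$, shows that this deformation extends to $X^b$, and in particular to $X^b_{n+1}$. Since $\Hom_S(T,-)\to\Def_{\bar E}$ is formally smooth, the homomorphism $T\to R_n$ lifts to a homomorphism of $S$-algebras $T\to R_{n+1}$. Thus there is $a'\equiv a\pmod{\pi^n}$ such that $f(b,a')\equiv0\pmod{\pi^{n+1}}$ for all $f\in J$.

By~\eqref{eq:hull}, the partial derivatives $\partial f/\partial x_i$ take values in $\pi R$ at $(b,a')$. Taylor expansion gives
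\[
f(b,a)\equiv f(b,a')\equiv0\pmod{\pi^{n+1}}.
\]
This completes the induction and proves~\eqref{eq:vanish}.

By the Weierstrass preparation theorem, a nonzero power series over $R$ in one variable has finitely many zeros in $\pi R$. By induction on the number of variables, a power series over $R$ that vanishes on a product of infinite subsets of $\pi R$ is zero. So~\eqref{eq:vanish} implies $J=0$, and $\Def_{\bar E}$ is formally smooth over $S$.

Consequently, $E$ extends to a compatible system of perfect complexes on the schemes $\X\otimes_SS/\m^n$, for $n\ge m$. By the Grothendieck existence theorem for complexes~\cite[Section 3.6]{Lieblich}, this system comes from a perfect complex on $\X$.
\qed

\end{document}
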